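# Symmetric Properties of Markovian Data Cost Only the Relaxation Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The entropy and support size of a distribution on $n$ symbols can be estimated from $O(n/\log n)$ independent samples. We study such problems when the data are a single trajectory of an unknown, possibly hidden, Markov chain, and the target is a property of the stationary marginal. Downsampling to near-independence loses a logarithmic factor, which cancels the whole gain over the plug-in estimator. We show that this loss is unnecessary for every label-invariant problem. If the problem can be solved with $m$ independent samples, then it can be solved, with accuracy worse by at most a constant factor, from $O(\tau m)$ steps of any chain with relaxation time $\tau$. There is no dependence on the mixing time or on the number of hidden states, and a matching lower bound holds problem by problem. In particular, estimating entropy or support size takes $\Theta(\tau n/\log n)$ steps.

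## 1 Introduction

A property of a discrete distribution is *symmetric* if it is unchanged when the symbols are relabelled. Entropy, support size and uniformity are the standard examples. Their theory is largely developed for independent and identically distributed (IID) samples. Yet text, network crawls and Monte Carlo output are dependent, and the optimal IID methods are sensitive to this. They draw their information from repeated symbols, and a Markov chain can produce repeats simply by staying in place.

*We ask whether the optimal IID rates survive Markovian dependence, with the sample size multiplied only by the relaxation time.*

**Symmetric properties in the IID setting:** Valiant and Valiant [18] showed that entropy and support size have sample complexity $\Theta(n/\log n)$. Polynomial approximation later gave the sharp dependence on the accuracy for these properties [10, 20, 21], for the distance to uniformity [9], and for the sorted distribution [5]. Testing uniformity takes $\Theta(\sqrt n/\varepsilon^2)$ samples [16].

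**Our contribution:** We answer the question affirmatively for all symmetric problems at once. Theorem 1 converts any IID algorithm that uses $m$ samples into one that uses $O(\tau m)$ steps. The chain may be unknown, hidden and non-reversible. Proposition 1 shows that the factor $\tau$ is needed for each problem, and Proposition 2 shows that no such conversion exists without symmetry. Table 1 lists some consequences. To our knowledge, no estimator of the stationary entropy from $o(n)$ steps was known for general chains, even when $\tau$ is constant.

The main step is an approximation theorem. After a rough pilot estimate, the mean of any bounded symmetric statistic of $m$ samples is close to a low-variance polynomial of degree $O(m/\log m)$ in the unknown distribution. A trajectory of length $O(\tau m)$ contains that many nearly independent blocks.

| Problem | IID | Downsampling | **This paper (tight)** |
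|---|---|---|---|
| Entropy, error $\varepsilon$ [10, 20] | $\frac{n}{\varepsilon\log n}$ | $\frac{\tau n}{\varepsilon}$ | $\frac{\tau n}{\varepsilon\log n}$ |
| Support size, error $\varepsilon n$ [21] | $\frac{n\log^2(1/\varepsilon)}{\log n}$ | $\tau n\log^2\frac1\varepsilon$ | $\frac{\tau n\log^2(1/\varepsilon)}{\log n}$ |
| $\ell_1$ distance to uniform [9] | $\frac{n}{\varepsilon^2\log n}$ | $\frac{\tau n}{\varepsilon^2}$ | $\frac{\tau n}{\varepsilon^2\log n}$ |
| Sorted distribution in $\ell_1$ [5] | $\frac{n}{\varepsilon^2\log n}$ | $\frac{\tau n}{\varepsilon^2}$ | $\frac{\tau n}{\varepsilon^2\log n}$ |
| Uniformity testing [16] | $\frac{\sqrt n}{\varepsilon^2}$ | $\frac{\tau\sqrt n\log n}{\varepsilon^2}$ | $\frac{\tau\sqrt n}{\varepsilon^2}$ |
| Any symmetric test | $m\ge2$ | $\tau m\log(mn)$ | $\tau m$ |

*Table 1: Orders of sample complexity at constant confidence. The first five rows take $n^{-c}\le\varepsilon\le c$ for a small absolute constant $c$. For support size, nonzero masses are at least $1/n$.*

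**Related work on inference from Markovian data:** Han et al. [4] estimate the entropy *rate* of a fully observed chain, and [2, 19] test its transition matrix. Those problems concern the kernel, which for us is an unknown nuisance parameter. The closest work on the marginal is by Pananjady, Muthukumar and Thangaraj [15] and Nakul, Muthukumar and Pananjady [13]. They estimate the stationary mass of the symbols seen a given number of times, by leaving out windows of the trajectory. The latter paper points to the failure of Poissonization as an obstacle under dependence. Ben-Hamou, Oliveira and Peres [1] estimate the size of a graph from simple random walks. Garg et al. [3] test independent but non-identically distributed samples.

**Polynomial methods:** Separating frequent from rare symbols and estimating a polynomial without bias come from [10, 20]. There the polynomial is univariate and designed for one property, whereas ours is multivariate and approximates an arbitrary algorithm. We also use Hoeffding's decomposition of U-statistics [7], polar forms [17], and the square-root saving in degree familiar from [14].

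Section 2 gives the setup and Section 3 the main results. Section 4 presents the tools and Section 5 the intermediate theorems. All proofs are in the Supplement.

## 2 Problem Setup and Preliminaries

**Assumption 1.** $(S_t)_{t\ge1}$ is a stationary Markov chain on an arbitrary measurable space, with kernel $P$ and stationary law $\pi$. We observe $Y_t=h(S_t)\in[n]$, whose law is $p$. None of $P,\pi,h$ is known.

**Assumption 2.** $\|P^\tau-\Pi\|\le 1/2$ as an operator on $L^2(\pi)$, where $\Pi f=\pi(f)$ and $\tau\ge1$ is an integer.

The least such $\tau$ is the *relaxation time*. For a reversible chain it has the order of the inverse absolute spectral gap. Random emissions are covered: append an IID variable to the state, which does not increase the norm in Assumption 2.

A *problem* consists of a set $\mathcal P$ of distributions on $[n]$ and a map $\theta$ from $\mathcal P$ to a separable metric space $(\Theta,\operatorname{dist})$. We assume that the metric has *negative type*, meaning that $\operatorname{dist}(x,y)=\|\iota(x)-\iota(y)\|^2$ for some map $\iota$ into a Hilbert space. The real line and $\ell_1$ are examples. An output has *accuracy* $r$ if it is within distance $r$ of $\theta(p)$. A *test* is the case $\Theta=\{0,1\}$.

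The problem has *$k$ named symbols* if $\mathcal P$ and $\theta$ are invariant under all permutations of $[n]$ that fix $1,\dots,k$. Symmetric problems have $k=0$, and every problem qualifies with $k=n$.

### 2.1 Markov chain correlation bounds

Keeping every $\tau$-th observation reduces Assumption 2 to the case $\tau=1$. Then $\|P^\ell-\Pi\|=\|(P-\Pi)^\ell\|\le2^{-\ell}$ for $\ell\ge1$. By the Markov property, every square-integrable random vector $\xi$ determined by $(S_u)_{u\ge t+\ell}$ satisfies
$$\mathbb E\big\|\mathbb E[\xi\mid S_1,\dots,S_t]-\mathbb E\xi\big\|^2\le4^{-\ell}\,\mathbb E\|\xi\|^2. \tag{1}$$
Summing the covariances gives
$$\operatorname{Var}\Big(\sum_{t=1}^Lf(S_t)\Big)\le3L\,\pi(f^2). \tag{2}$$
Vector norms are Euclidean. Products and square roots of vectors are taken coordinatewise.

## 3 Main Results

**Theorem 1.** *There is an absolute constant $C$ with the following property. Suppose a problem with $k$ named symbols can be solved to accuracy $r>0$, with probability at least $2/3$, from $m\ge1$ IID samples. Then for every $\tau$ and every $\delta\in(0,1/2)$ there is a randomized estimator that uses at most*
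$$C\,\tau\,\big(m+k\log(k+2)\big)\log(1/\delta)$$
*observations and has accuracy $9r$ with probability at least $1-\delta$, for every chain satisfying Assumptions 1 and 2 with $p\in\mathcal P$.*

For a test, take $r=1/10$, so that accuracy $9r$ means a correct answer. The converse holds for each problem separately.

**Proposition 1.** *Suppose an estimator using $N$ observations has accuracy $r$ with probability at least $3/4$, for all reversible chains on $[n]$ satisfying Assumptions 1 and 2 with $p\in\mathcal P$. Then $1+12N/\tau$ IID samples give accuracy $r$ with probability at least $2/3$.*

**Corollary 1.** *At success probability $3/4$, every symmetric test with IID sample complexity $m\ge2$ has trajectory complexity $\Theta(\tau m)$. The problems in Table 1 have the trajectory complexities in its last column.*

Some restriction on named symbols is necessary.

**Proposition 2.** *For every $N$ there is a test on a finite alphabet that can be solved from two IID samples, but for which no procedure using $N$ observations has worst-case success probability above $1/2$. This holds even for reversible chains with $\tau=1$.*

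**Remark 1.** With $k=n$, Theorem 1 shows that *any* problem can be solved from $O(\tau(m+n\log n))$ observations.

**Remark 2.** The estimator need not know $\tau$. Since $\|P^t-\Pi\|$ is non-increasing in $t$, it can use the largest spacing that its budget allows. For a non-stationary start, discard observations until the chain is within total variation distance $\delta$ of $\pi$. This adds $\delta$ to the failure probability.

The proof of Theorem 1 reduces to estimating the mean of a bounded statistic. The *signature* of a sample records the count of each named symbol and, for each $j\ge1$, the number of unnamed symbols that occur exactly $j$ times. From now on, $T$ is a function from signatures of $m$ samples to the unit ball of a Euclidean space. We write $\mathbb E_pT$ for its mean under IID sampling from $p$.

## 4 Main Technical Tools

**Warm-up with downsampling:** Let $\tau=1$. By (1), $m$ observations at spacing $O(\log(mn))$ are nearly independent, which gives the third column of Table 1. The logarithm cannot be removed in this way. For the chain that stays in place with probability $1/2$ and otherwise resamples, a spacing of $o(\log m)$ leaves many spurious repeats.

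Instead we keep blocks of length $L\asymp\log m$, separated by gaps of the same length. The empirical distribution $W_b$ of block $b$ has mean $p$, and by (2) its covariance is at most $(3/L)\operatorname{diag}(p)$. Different blocks are nearly independent, so for example $\langle W_1,W_2\rangle$ is almost unbiased for $\sum_ip_i^2$. Thus the total length controls the variance, while the number of blocks limits the degree of the polynomials we can estimate. With total length $O(m)$, we can afford degree $O(m/\log m)$.

We work under two conditions, both removed in the Supplement.

- **C.1** $\tau=1$, $k\le m/\log m$, and $m$ exceeds a sufficiently large absolute constant.
- **C.2** $n=m^3+k$, and $p_i\ge m^{-6}$ for all $i$.

Every $o(1)$ tends to zero as $m\to\infty$, uniformly in $T$, $k$ and the chain. Put
$$\mu=4m,\qquad\lambda=\mu p,\qquad L=\lceil10\log_2m\rceil,\qquad J=\lceil\tfrac14\log_2m\rceil,\qquad\Lambda=J/700.$$
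The first $N_0$ observations form a pilot sample. Block $b$ consists of the times in $(N_0+(2b-1)L,\;N_0+2bL]$.

Our first lemma makes the blocks an exact martingale. It conditions a logarithmic number of steps back and bounds the conditional covariance through the spectral gap, as Kumar and Sarkar [11, Lemma 3] do for matrix products. A coupling then removes the remaining bias.

**Lemma 1.** *Assume C.1 and C.2, and let $B\le m$. On an enlarged probability space there are a filtration $(\mathcal G_b)$ with $\mathcal G_0=\sigma(S_1,\dots,S_{N_0})$ and bounded adapted vectors $\zeta_1,\dots,\zeta_B$ such that*
$$\mathbb E[\zeta_b\mid\mathcal G_{b-1}]=0,\qquad\mathbb E[\zeta_b\zeta_b^{\top}\mid\mathcal G_{b-1}]\preceq I. \tag{3}$$
*With probability at least $1-2/m$, we have $\mu W_b=\lambda+\sqrt{(4\mu/L)\lambda}\,\zeta_b$ for all $b\le B$.*

For a vector-valued entire function $f$ on $\mathbb C^n$ and $t>0$, define
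$$\|f\|_{\lambda,t}^2=\sum_{\alpha\in\mathbb N^n}\frac{t^{|\alpha|}\lambda^\alpha}{\alpha!}\|\partial^\alpha f(\lambda)\|^2=\mathbb E\big\|f(\lambda+\sqrt{t\lambda}\,Z)\big\|^2. \tag{4}$$
Here $Z$ has independent standard complex Gaussian coordinates. The equality follows by integrating the Taylor series over the phases of the $Z_i$ and using $\mathbb E|Z^\alpha|^2=\alpha!$.

Let $\Phi$ be a polynomial of degree at most $K\le B$. Its *polar form* $\Phi^{[B]}(z_1,\dots,z_B)$ is the unique symmetric function that is affine in each argument and equals $\Phi(z)$ at $(z,\dots,z)$. It is the U-statistic that estimates $\Phi$.

**Lemma 2.** *Let $B\ge2K$ and $s>0$, and let bounded adapted vectors $\zeta_b$ satisfy (3). If $\Phi$ is $\mathcal G_0$-measurable, then*
$$\mathbb E\Big[\big\|\Phi^{[B]}\big(\lambda+\sqrt{s\lambda}\,\zeta_1,\dots,\lambda+\sqrt{s\lambda}\,\zeta_B\big)-\Phi(\lambda)\big\|^2\,\Big|\,\mathcal G_0\Big]\le\|\Phi-\Phi(\lambda)\|_{\lambda,\,2s/B}^2.$$

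We control the norm (4) through an auxiliary Poisson experiment. Let $X$ have independent coordinates $X_i\sim\operatorname{Poi}(\lambda_i)$. For a bounded function $G$ on $\mathbb N^n$, define the entire function
$$G^\circ(z)=\sum_xG(x)\prod_i\frac{e^{-z_i}z_i^{x_i}}{x_i!},$$
so that $G^\circ(\lambda)=\mathbb EG(X)$. The next lemma is the standard Charlier expansion.

**Lemma 3.** *We have $\|G^\circ\|_{\lambda,1}^2\le\mathbb E\|G(X)\|^2$. If $G$ depends only on the coordinates in a set $I$, then for all $u\in\mathbb C^n$,*
$$\|G^\circ(\lambda+u)\|\le\|G\|_\infty\exp\Big(\tfrac12\sum_{i\in I}|u_i|^2/\lambda_i\Big).$$

Finally, we smooth $T$. Given a multiset with count vector $x$, keep each item independently with probability $1/2$. If at least $m$ items remain, apply $T$ to $m$ of them chosen uniformly. Otherwise return $0$. Let $g(x)$ be the expected result. Then $\|g\|_\infty\le1$ and
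$$\|\mathbb Eg(X)-\mathbb E_pT\|\le\mathbb P(\operatorname{Poi}(2m)<m)=o(1). \tag{5}$$

Fix $H$ with $[k]\subseteq H\subseteq[n]$. For $y\in\mathbb N^H$ and $F\in\mathbb N^J$, let $g^*(y,F)$ be the expected result for a multiset with counts $y$ on $H$ and, for each $j\le J$, with $F_j$ further unnamed symbols of multiplicity $j$. Write $F_j(x)=\#\{i\notin H:x_i=j\}$. Then $g(x)=g^*(x_H,F(x))$ whenever $x_i\le J$ for all $i\notin H$.

**Lemma 4.** $\displaystyle\|g^*(y,F)-g^*(y,F')\|\le2\sum_{j=1}^J2^{j/2}\big|\sqrt{F_j}-\sqrt{F'_j}\big|.$

## 5 Intermediate Theorems for the Reduction

Let $\hat\lambda$ be $\mu$ times the empirical distribution of the pilot. Define the *heavy* symbols and a centre by
$$H=[k]\cup\{i:\hat\lambda_i>\Lambda/2\},\qquad q_i=\hat\lambda_i\mathbf 1\{i\in H\}.$$

**Theorem 2.** *Assume C.1 and C.2. There are absolute constants $C_0$ and $a\ge1$ such that, for $N_0=C_0m$, with probability at least $1-2^{-12}-o(1)$,*
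$$\lambda_i\le\Lambda\ \text{ for all }i\notin H,\qquad|H|+\sum_{i\in H}\frac{(q_i-\lambda_i)^2}{\lambda_i}\le\frac{am}{\log m}. \tag{6}$$

So the heavy symbols are few and well located. The remaining symbols are numerous, and this is where symmetry is used. Put
$$d=\lceil m^{2/3}\rceil,\qquad D=Jd,\qquad A=(2d)^J(3n)^D.$$
Both $\log A$ and $D\Lambda$ are $O(m^{2/3}\log^2m)$.

**Theorem 3.** *Assume C.1 and C.2. For each $H\supseteq[k]$ there is a function $G=\sum_UG_U$ on $\mathbb N^n$, determined by $T$ and $H$, with the following properties.*

1. *The sum is over sets $U\subseteq[n]\setminus H$ with $|U|\le D$, and $G_U$ depends only on the coordinates in $H\cup U$.*
2. *$\sum_U\|G_U\|_\infty\le A$.*
3. *If $\lambda_i\le\Lambda$ for all $i\notin H$, then $\mathbb E\|G(X)-g(X)\|^2=o(1)$.*

Each term involves few symbols, so its Taylor series can be truncated early. Let $K=\lceil20am/\log m\rceil$, and let $\Phi$ be the Taylor polynomial of $G^\circ$ at $q$ of total degree $K$. It is determined by $T$ and the pilot.

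**Theorem 4.** *Under C.1, C.2 and (6), we have $\|\Phi(\lambda)-\mathbb E_pT\|=o(1)$ and $\|\Phi\|_{\lambda,1/16}\le2$.*

Our estimator is $\widehat T=\Phi^{[B]}(\mu W_1,\dots,\mu W_B)$ with $B\asymp m/\log m$. It is applied after a preprocessing step that enforces C.2.

**Theorem 5.** *Assume C.1, and let $n$ be arbitrary. There is a randomized estimator $\widehat T$ using $O(m)$ observations such that*
$$\mathbb P\big(\|\widehat T-\mathbb E_pT\|>10^{-3}\big)\le2^{-10}.$$

## 6 Conclusion

For symmetric problems, a trajectory of length $N$ is worth $\Theta(N/\tau)$ independent samples in the worst case over chains. Our result concerns sample complexity only. Its constants are large, and the general estimator is not computationally efficient. We also do not know whether the logarithm in the term $k\log(k+2)$ is necessary.

# Supplement

- Section S.1 proves the lower bounds.
- Section S.2 proves two auxiliary lemmas and Lemmas 1–4.
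- Section S.3 proves Theorems 2–5.
- Section S.4 proves Theorem 1 and Corollary 1.

## S.1 Lower Bounds

**Proof of Proposition 1.** Let $\gamma=1-2^{-1/\tau}\le1/\tau$. Consider the chain on $[n]$ that redraws its state from $p$ with probability $\gamma$ and otherwise stays in place. It is reversible, and $P^\tau-\Pi=\frac12(I-\Pi)$.

Simulating $N$ observations takes $1+\operatorname{Bin}(N-1,\gamma)$ IID samples. By Markov's inequality, this exceeds $1+12N/\tau$ with probability at most $1/12$. Abort in that case, and otherwise run the estimator. The success probability is at least $3/4-1/12=2/3$. ∎

**Proof of Proposition 2.** For some constant $\Delta\ge3$ there are arbitrarily large $\Delta$-regular graphs whose random walk satisfies $\|P-\Pi\|\le1/2$ [8]. Fix one with at least $3\Delta^{N+1}$ vertices. Call two vertices *far* if their distance exceeds $N$.

We share a secret bit $b$ among the vertices. For each far pair $\{u,v\}$, choose bits with $x_{uv}\oplus x_{vu}=b$. Let vertex $u$ emit $h(u)=(u,(x_{uv})_{v\text{ far from }u})$. Let $\mathcal P_b$ be the set of all laws of $h(u)$, for uniform $u$, that arise in this way. The sets $\mathcal P_0$ and $\mathcal P_1$ are disjoint, and the test asks for $b$.

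Two IID samples come from a far pair with probability at least $2/3$, and then they reveal $b$. On the other hand, $N$ consecutive states of the walk never contain a far pair. If the bits are chosen uniformly subject to the constraints, the law of the observations therefore does not depend on $b$. ∎

## S.2 Useful Results

The first two lemmas are standard spectral estimates, in the style of [6, 12].

**Lemma S.1.** *Let $\tau=1$, $|f|\le1$, $\pi(f)=0$ and $\pi(f^2)\le\sigma^2$. For real $z$ with $|z|\le1/4$,*
$$\mathbb E\exp\Big(z\sum_{t=1}^Nf(S_t)\Big)\le\exp(9Nz^2\sigma^2).$$

*Proof.* The left side equals $\pi((e^{zf}P)^N1)$. Write a function as $c+u$, with $c$ constant and $\pi(u)=0$. Write its image under $e^{zf}P$ as $c'+u'$ in the same way. We have
$$\pi(Pu)=0,\quad\|Pu\|\le\tfrac12\|u\|,\quad\pi(e^{zf})\le1+z^2\sigma^2,\quad\|e^{zf}-1\|\le2|z|\sigma,\quad e^{zf}\le\tfrac32.$$
Hence
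$$|c'|\le(1+z^2\sigma^2)|c|+|z|\sigma\|u\|,\qquad\|u'\|\le2|z|\sigma|c|+\tfrac34\|u\|.$$
So $|c|+4|z|\sigma\|u\|$ grows by a factor of at most $1+9z^2\sigma^2$ at each step. It starts at $1$. ∎

**Lemma S.2.** *Let $\tau=1$. Suppose a randomized procedure reads $N_1$ consecutive observations and fails with probability at most $2^{-10}$. Run it with independent coins on $w$ windows, each starting five steps after the previous one ends. Then at least half of the runs fail with probability at most $2^{-w}$.*

*Proof.* Let $Qf(s)=\mathbb E[\mathbf 1_{\rm fail}\,f(S_{N_1})\mid S_1=s]$. Since $|Qf|\le P^{N_1-1}|f|$, we have $\|Q\|\le1$. Also $\|Q1\|^2\le\pi(Q1)\le2^{-10}$. Therefore
$$\|QP^5\|\le\|Q\Pi\|+\|P^5-\Pi\|\le1/16.$$
The probability that $j$ specified runs all fail is $\pi(R_1\cdots R_w1)$. Here $R_i=QP^5$ for the specified runs, and $R_i=P^{N_1+4}$ for the others. This is at most $16^{-j}$. A union bound gives $2^w16^{-w/2}=2^{-w}$. ∎

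**Proof of Lemma 1.** Let $V_b=\operatorname{diag}(p)^{-1/2}(W_b-p)$. Then $\mathbb EV_b=0$ and $\|V_b\|^2\le2m^6$. By (2), $\mathbb EV_bV_b^\top\preceq(3/L)I$.

Let $\xi_1,\dots,\xi_B$ be IID Bernoulli variables with mean $\eta=m^{-2}$, independent of the chain. Let $\mathcal G_b$ be generated by $\xi_1,\dots,\xi_b$ and the chain up to time $N_0+2bL$. Put
$$e_b=\mathbb E[V_b\mid\mathcal G_{b-1}],\qquad\Sigma_b=\mathbb E[V_bV_b^\top\mid\mathcal G_{b-1}].$$
Since $4^{-L}\le m^{-20}$, (1) gives
$$\mathbb E\|e_b\|^2\le2m^{-14},\qquad\mathbb E\|\Sigma_b-\mathbb E\Sigma_b\|_F^2\le4m^{-8}.$$
Let $E_b\in\mathcal G_{b-1}$ be the event that both norms are at most $m^{-2}$. Then $\mathbb P(E_b^c)\le6m^{-4}$. Define
$$\widetilde V_b=\mathbf 1_{E_b}\Big[(1-\xi_b)V_b-\xi_b\frac{1-\eta}{\eta}e_b\Big].$$
Its conditional mean is zero. Its conditional second moment is
$$\mathbf 1_{E_b}\Big[(1-\eta)\Sigma_b+\frac{(1-\eta)^2}{\eta}e_be_b^\top\Big]\preceq\Big(\frac3L+\frac2{m^2}\Big)I\preceq\frac4LI.$$
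Moreover, $\mathbb P(\widetilde V_b\ne V_b)\le\eta+6m^{-4}\le2m^{-2}$. Take $\zeta_b=(\sqrt L/2)\widetilde V_b$. The last claim follows from $\mu W_b=\lambda+\sqrt{\mu\lambda}\,V_b$ and a union bound. ∎

**Proof of Lemma 2.** Condition on $\mathcal G_0$. We first claim that, if $\Psi(\zeta_1,\dots,\zeta_B)$ is affine in each vector argument, then $\mathbb E\|\Psi\|^2$ is at most the sum of the squared norms of its monomial coefficients. Write $\Psi=\Psi_0+\sum_i\zeta_{B,i}\Psi_i$, where $\Psi_0,\dots,\Psi_n$ depend only on the earlier vectors. By (3),
$$\mathbb E\big[\|\Psi\|^2\mid\mathcal G_{B-1}\big]\le\|\Psi_0\|^2+\sum_i\|\Psi_i\|^2.$$
The claim follows by induction on $B$.

Write $(B)_j=B(B-1)\cdots(B-j+1)$. Then
$$\Phi^{[B]}(\lambda+u_1,\dots,\lambda+u_B)=\sum_{j=0}^K\frac1{(B)_j}\sum_{b_1<\dots<b_j}\nabla^j\Phi(\lambda)[u_{b_1},\dots,u_{b_j}].$$
Indeed, the right side is symmetric and multi-affine, and on the diagonal it is the Taylor expansion of $\Phi$. These properties determine it, because a symmetric multilinear form is determined by its diagonal.

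Apply the claim to the terms with $j\ge1$, with $u_b=\sqrt{s\lambda}\,\zeta_b$. The expectation in the lemma is at most
$$\sum_{j=1}^K\binom Bj\frac{s^j}{(B)_j^2}\sum_{|\alpha|=j}\frac{j!}{\alpha!}\lambda^\alpha\|\partial^\alpha\Phi(\lambda)\|^2=\sum_{1\le|\alpha|\le K}\frac{s^{|\alpha|}\lambda^\alpha}{(B)_{|\alpha|}\,\alpha!}\|\partial^\alpha\Phi(\lambda)\|^2.$$
Finally, $(B)_j\ge(B/2)^j$ for $j\le K$. ∎

**Proof of Lemma 3.** Let $\ell_u(x)=\prod_ie^{-u_i}(1+u_i/\lambda_i)^{x_i}$. Then
$$G^\circ(\lambda+u)=\mathbb E[G(X)\ell_u(X)],\qquad\mathbb E[\ell_u(X)\ell_v(X)]=\exp\Big(\sum_iu_iv_i/\lambda_i\Big).$$
We may differentiate under the expectations, since $X$ has all exponential moments. By the second identity, the functions $c_\alpha=\partial_u^\alpha\ell_u|_{u=0}$ are orthogonal, with $\mathbb Ec_\alpha^2=\alpha!/\lambda^\alpha$. By the first, $\partial^\alpha G^\circ(\lambda)=\mathbb E[Gc_\alpha]$. Bessel's inequality gives the first assertion.

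If $G$ depends only on the coordinates in $I$, the other factors of $\ell_u$ integrate to $1$. Cauchy–Schwarz and the second identity with $v=\bar u$ give the second assertion. ∎

**Proof of Lemma 4.** By telescoping, it suffices to increase one $F_j$ by $1$. Each symbol of multiplicity $j$ vanishes under thinning with probability $\rho=2^{-j}$. Given the number of these symbols that survive, their new multiplicities are IID with a fixed law. The result ignores their labels. So the difference of expectations is at most the $L^1$ distance between $\operatorname{Bin}(F_j,1-\rho)$ and $\operatorname{Bin}(F_j+1,1-\rho)$.

The likelihood ratio of the first law to the second is $V/((F_j+1)\rho)$, where $V\sim\operatorname{Bin}(F_j+1,\rho)$ counts the vanished symbols. The $L^1$ distance is at most the standard deviation of this ratio, which is at most
$$\frac{2^{j/2}}{\sqrt{F_j+1}}\le2\cdot2^{j/2}\big(\sqrt{F_j+1}-\sqrt{F_j}\big).\qquad∎$$

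## S.3 Proofs of the Intermediate Theorems

**Proof of Theorem 2.** Fix $i$, and let $w=\frac14\max(p_i,\Lambda/\mu)$. Apply Lemma S.1 with $f=\mathbf 1\{h=i\}-p_i$, $\sigma^2=4w$ and $z=\pm1/72$. This gives
$$\mathbb P\big(|\hat\lambda_i-\lambda_i|>\tfrac14\max(\lambda_i,\Lambda)\big)\le2e^{-N_0w/144}\le2e^{-N_0\Lambda/(576\mu)}.$$
Since $\Lambda\asymp\log m$, this is at most $2m^{-4}$ for a large enough integer $C_0\ge12$. As $n\le2m^3$, with probability $1-o(1)$ no symbol has such a deviation. In that case every $i$ with $\lambda_i>\Lambda$ lies in $H$, and
$$H\subseteq H^*:=[k]\cup\{i:\lambda_i>\Lambda/4\}.$$

The set $H^*$ is deterministic, and $|H^*|\le k+4\mu/\Lambda=O(m/\log m)$. By (2),
$$\mathbb E(\hat\lambda_i-\lambda_i)^2/\lambda_i\le3\mu/N_0\le1.$$
By Markov's inequality, $\sum_{i\in H^*}(\hat\lambda_i-\lambda_i)^2/\lambda_i\le2^{12}|H^*|$ with probability at least $1-2^{-12}$. This proves (6). ∎

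**Proof of Theorem 3.**

*Construction.* Let $M=3\mu$. For real $\varphi$, let $R(\varphi)$ be the integer in $[0,M]$ whose square root is nearest to $\sqrt M\,|\sin(\varphi/2)|$, with ties broken downward. Then $R$ is even and $2\pi$-periodic.

The Fejér kernel
$$\kappa(u)=\frac{\sin^2(du/2)}{2\pi d\,\sin^2(u/2)}$$
is a probability density on $[-\pi,\pi]$ and an even trigonometric polynomial of degree less than $d$. Since $\kappa(u)=O(\min(d,1/(du^2)))$, we have $\int|u|\kappa(u)\,du=O(\log d/d)$. Define
$$Q(y,\varphi)=\int_{[-\pi,\pi]^J}g^*\big(y,R(\varphi_1+u_1),\dots,R(\varphi_J+u_J)\big)\prod_j\kappa(u_j)\,du.$$
Then $\|Q\|\le1$, and $Q$ is an even trigonometric polynomial of degree less than $d$ in each $\varphi_j$. Hence
$$Q(y,\varphi)=\sum_{\nu\in\{0,\dots,d-1\}^J}c_\nu(y)\prod_j\cos(\nu_j\varphi_j),\qquad\|c_\nu(y)\|\le2^J.$$
With $\mathsf C_\ell$ the Chebyshev polynomial of degree $\ell$, set
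$$G(x)=\sum_\nu c_\nu(x_H)\prod_{j=1}^J\mathsf C_{\nu_j}\Big(1-\frac{2F_j(x)}M\Big).$$

*Properties 1 and 2.* Expand $G$ in the indicators $\mathbf 1\{x_i=j\}$ with $i\notin H$. Each monomial involves at most $D$ symbols outside $H$. Let $G_U$ collect the monomials whose set of such symbols is $U$.

By the three-term recurrence, the absolute coefficients of $\mathsf C_\ell$ sum to at most $3^\ell$. Those of $1-2F_j/M$ sum to at most $1+2n/M\le n$. Therefore
$$\sum_U\|G_U\|_\infty\le d^J2^J(3n)^D=A.$$

*Property 3.* Suppose $\sum_ix_i\le M$. Then we can write $F_j(x)=M\sin^2(\varphi_j/2)$, so that $1-2F_j(x)/M=\cos\varphi_j$. Thus $G(x)=Q(x_H,\varphi)$, and $\|G(x)\|\le1$.

The number $\sqrt M|\sin((\varphi_j+u)/2)|$ is within $\sqrt M|u|/2$ of $\sqrt{F_j(x)}$. Since $F_j(x)$ is one of the candidates in the rounding,
$$\big|\sqrt{R(\varphi_j+u)}-\sqrt{F_j(x)}\big|\le\sqrt M\,|u|.$$
If also $x_i\le J$ for all $i\notin H$, Lemma 4 gives
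$$\|G(x)-g(x)\|=O\Big(\frac{2^{J/2}\sqrt M\log d}{d}\Big)=O\big(m^{-1/24}\log m\big).$$

It remains to bound the two exceptional events. Since $e/700<2^{-8}$,
$$\mathbb P(X_i>J\text{ for some }i\notin H)\le\sum_{i\notin H}\frac{\lambda_i^{J+1}}{(J+1)!}\le\mu\Big(\frac{e\Lambda}J\Big)^J\le\mu2^{-8J}\le\frac4m.$$
Also, $\mathbb P(\sum_iX_i>M)\le e^{(e-1)\mu-3\mu}\le e^{-\mu}$. As $\|G\|\le A$ everywhere,
$$\mathbb E\|G(X)-g(X)\|^2\le o(1)+16/m+(A+1)^2e^{-\mu}=o(1).\qquad∎$$

**Proof of Theorem 4.** By Theorem 3, Lemma 3 and (5),
$$\|G^\circ(\lambda)-\mathbb E_pT\|=o(1),\qquad\|G^\circ\|_{\lambda,1/16}\le\|G^\circ\|_{\lambda,1}\le1+o(1).$$
The norm (4) dominates the value at $\lambda$. It therefore suffices to prove $\|G^\circ-\Phi\|_{\lambda,1/16}=o(1)$.

Let $\Phi_U$ be the Taylor polynomial of $G_U^\circ$ at $q$ of degree $K$, so that $\Phi=\sum_U\Phi_U$. Cauchy's estimate for the function $w\mapsto G_U^\circ(q+w(z-q))$ gives
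$$\|G_U^\circ(z)-\Phi_U(z)\|\le2^{-K}\max_{|w|=2}\big\|G_U^\circ(q+w(z-q))\big\|.$$
Take $z=\lambda+\frac14\sqrt\lambda\,Z$. The argument on the right is $\lambda+u$, where $u=(w-1)(\lambda-q)+\frac w4\sqrt\lambda\,Z$. For $|w|=2$,
$$\frac{|u_i|^2}{2\lambda_i}\le9\,\frac{(\lambda_i-q_i)^2}{\lambda_i}+\frac{|Z_i|^2}4.$$
Let $\chi=\sum_{i\in H}(\lambda_i-q_i)^2/\lambda_i$. For $i\in U$ we have $q_i=0$, so $(\lambda_i-q_i)^2/\lambda_i=\lambda_i\le\Lambda$. Lemma 3 now yields
$$\|G_U^\circ(z)-\Phi_U(z)\|\le2^{-K}\|G_U\|_\infty\exp\Big(9\chi+9D\Lambda+\tfrac14\sum_{i\in H\cup U}|Z_i|^2\Big).$$

Take $L^2$ norms in $Z$, using $\mathbb Ee^{|Z_i|^2/2}=2$, and sum over $U$. By (4) and (6),
$$\|G^\circ-\Phi\|_{\lambda,1/16}\le2^{-K}A\,e^{9\chi+9D\Lambda}\,2^{(|H|+D)/2}\le\exp\Big(-(20\log2-9)\frac{am}{\log m}+O(m^{2/3}\log^2m)\Big).$$
This tends to zero, because $20\log2>9$. ∎

**Proof of Theorem 5.**

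*Enforcing C.2.* Hash each unnamed symbol independently to a uniform element of $\{k+1,\dots,k+m^3\}$. Then replace each observation, independently with probability $m^{-2}$, by a uniform element of $[k+m^3]$. Given the hash function, the new observations satisfy Assumptions 1 and 2 with $\tau=1$. Their marginal $p'$ satisfies C.2.

The same operations change the signature of $m$ IID samples with probability at most $\binom m2m^{-3}+m^{-1}\le2/m$. Averaging over the hash function gives $\mathbb E\|\mathbb E_{p'}T-\mathbb E_pT\|\le4/m$. So this difference is at most $m^{-1/2}$ with probability $1-o(1)$. Fix the hash function and write $p$ for $p'$.

*Estimation.* Let $B=\max(2K,\lceil C_1m/L\rceil)$, where $C_1\ge512$ is an absolute constant. Then $B\le m$ for large $m$. Since $KL=O(m)$, the estimator $\widehat T=\Phi^{[B]}(\mu W_1,\dots,\mu W_B)$ uses $N_0+2BL=O(m)$ observations.

Put $s=4\mu/L$ and $t=2s/B$, so that $t\le32/C_1\le1/16$. By Lemma 1, except with probability $2/m$, $\widehat T$ equals
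$$\widetilde T=\Phi^{[B]}\big(\lambda+\sqrt{s\lambda}\,\zeta_1,\dots,\lambda+\sqrt{s\lambda}\,\zeta_B\big).$$
Both $\Phi$ and the event (6) are $\mathcal G_0$-measurable. On that event, Lemma 2 and Theorem 4 give
$$\mathbb E\big[\|\widetilde T-\Phi(\lambda)\|^2\mid\mathcal G_0\big]\le\|\Phi-\Phi(\lambda)\|_{\lambda,t}^2\le16t\,\|\Phi\|_{\lambda,1/16}^2\le2048/C_1.$$
For large enough $C_1$, Chebyshev's inequality gives $\|\widetilde T-\Phi(\lambda)\|\le10^{-4}$ with conditional probability at least $1-2^{-12}$. By Theorem 4, $\|\Phi(\lambda)-\mathbb E_pT\|=o(1)$.

Together with Theorem 2, this shows that the total error is at most $10^{-4}+o(1)$, except with probability $2^{-11}+o(1)$. The theorem follows for large $m$. ∎

## S.4 Main Results: Details and Proofs

**Proof of Theorem 1.** Keep every $\tau$-th observation, so that we may assume $\tau=1$. The IID algorithm can ignore extra samples, so we may replace $m$ by $\max(m,m_0,\lceil2k\log(k+2)\rceil)$, where $m_0$ is a large absolute constant. Then $k\le m/\log m$, and C.1 holds.

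*A bounded statistic.* Let $\mathcal A$ be the IID algorithm, preceded by a uniformly random reordering of the sample and a uniformly random permutation of the unnamed symbols. By invariance of the problem, $\mathcal A$ has the same guarantee. The law of its output now depends only on the signature.

The metric has negative type and the Gaussian kernel is positive definite. Hence there is a map $\Xi$ from $\Theta$ to the unit sphere of a Hilbert space such that
$$\langle\Xi(x),\Xi(y)\rangle=\exp\big(-\operatorname{dist}(x,y)/(4r)\big).$$
Let $T$ be the expectation of $\Xi(\mathcal A)$ given the signature. Set $T=0$ on signatures that cannot occur over $[n]$. There are finitely many signatures, so $T$ takes values in a finite-dimensional unit ball.

*Amplification.* Run the estimator of Theorem 5 on $\lceil\log_2(1/\delta)\rceil$ windows, as in Lemma S.2. With probability at least $1-\delta$, more than half of the estimates are within $10^{-3}$ of $\mathbb E_pT$. Select an estimate $\widehat T$ that is within $2\cdot10^{-3}$ of more than half of the estimates. On this event such an estimate exists, and $\|\widehat T-\mathbb E_pT\|\le0.003$. The number of observations used is as claimed.

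*Decoding.* From a fixed countable dense subset of $\Theta$, output a point $\hat\theta$ that maximizes $\langle\widehat T,\Xi(y)\rangle$ to within $0.01$. Put
$$u(y)=\langle\mathbb E_pT,\Xi(y)\rangle=\mathbb E\exp\big(-\operatorname{dist}(\mathcal A,y)/(4r)\big).$$
The IID guarantee gives $u(\theta(p))\ge\frac23e^{-1/4}>0.51$. Hence $u(\hat\theta)>0.51-0.016>0.49$. On the other hand, if $\operatorname{dist}(y,\theta(p))>9r$, the triangle inequality gives
$$u(y)\le\tfrac13+\tfrac23e^{-2}<0.43.$$
Therefore $\operatorname{dist}(\hat\theta,\theta(p))\le9r$. ∎

**Proof of Corollary 1.** For tests, Theorem 1 with $k=0$, $r=1/10$ and $\delta=1/4$ gives the upper bound. Proposition 1 gives $N\ge\tau(m-1)/12\ge\tau m/24$.

The estimation problems in Table 1 are symmetric and take values in $\mathbb R$ or $\ell_1$. Their IID complexities, listed in the second column, change by a constant factor when $\varepsilon$ is replaced by $\varepsilon/9$. Theorem 1 with $r=\varepsilon/9$ gives the upper bounds, and Proposition 1 with $r=\varepsilon$ gives the lower bounds. ∎
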